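\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem*{thmmain}{\bf Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qua}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\lieso}{\mathfrak{so}}
\newcommand{\liesu}{\mathfrak{su}}
\newcommand{\liesp}{\mathfrak{sp}}
\newcommand{\lieu}{\mathfrak{u}}
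\newcommand{\Fr}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\I}{\mathrm I}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Linearity of Actions in Positive Curvature]{Linearity of Isometric Actions of Small Cohomogeneity in Positive Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B. Wilking proved that a simply connected positively curved manifold of cohomogeneity $k\geq1$ and dimension at least $18(k+1)^2$ is tangentially homotopy equivalent to a rank one symmetric space. We show that above an explicit quadratic bound, which is smaller than his for $k\geq5$, the manifold is equivariantly diffeomorphic to a rank one symmetric space with a linear action. We also linearize all actions to which Wilking's chain theorem applies, with no restriction on the dimension or the fundamental group.
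\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about manifolds with positive sectional curvature was found by assuming a large group of isometries, see the survey \cite{Gr}. One measure for the size of an action of a compact Lie group $G$ on $M$ is the \emph{cohomogeneity} $k=\dim(M/G)$. For $k\leq1$ the picture in high dimensions is complete. A closed simply connected positively curved $G$-manifold is equivariantly diffeomorphic to a rank one symmetric space with an isometric action if $k=0$ and $\dim M>24$, see \cite{WZ}, or if $k=1$ and $\dim M>13$, see \cite{Ve} and \cite{GWZ}. For $k\geq2$, classifications up to diffeomorphism are known under further hypotheses, for example for actions with a large fixed point set \cite{GS}, \cite{GK}, and for polar actions \cite{FGT}.

The general result for arbitrary $k$ is due to B. Wilking \cite[Corollary 3]{Wi}: if $M$ is simply connected, $k\geq1$ and $\dim M\geq18(k+1)^2$, then $M$ is tangentially homotopy equivalent to a rank one symmetric space. Its main ingredient is his \emph{chain theorem}. This gives the same conclusion whenever $SO(n)$, $SU(n)$ or $Sp(n)$ acts non-trivially with a standard block $SO(3)$, $SU(3)$ or $Sp(2)$, respectively, in the principal isotropy group. These results do not determine the smooth structure or the action. For homotopy spheres of dimension at least $18(k+1)^2$, Wilking reduced the possibilities to the standard sphere and the Brieskorn spheres \cite[Theorem 4]{Wi}.

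This leaves the question whether, for fixed $k$ and in high dimensions, $M$ is \emph{diffeomorphic} to a rank one symmetric space and the action is linear. In the same direction, K. Grove asked in \cite{Gr} whether positively curved homotopy spheres of cohomogeneity at most three are standard. The distinction between homotopy type and diffeomorphism type has become more pressing with the recent preprint \cite{GG}, in which positively curved exotic spheres are constructed in infinitely many dimensions.

We call an action \emph{linear} if it is equivariantly diffeomorphic to an isometric action on a Riemannian quotient $\sph/L$, where $\sph$ is a round sphere and $L$ is a compact group of isometries acting freely. In this paper we prove:

\begin{thmmain}
Let a compact connected Lie group act isometrically with cohomogeneity $k\geq1$ on a closed connected manifold $M$ with positive sectional curvature. If
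\[
\dim M\ \geq\ (k+1)\max\{8k+40,\,97\},
\]
then the action is linear. In particular, if $M$ is simply connected, then it is diffeomorphic to a sphere or to a complex or quaternionic projective space.
\end{thmmain}

For $k\geq5$ this improves both the hypothesis and the conclusion of Wilking's result. For $k=2,3,4$ our bounds are $291$, $388$, $485$, whereas his are $162$, $288$, $450$, and we do not settle the finitely many dimensions in between. Grove's question has a positive answer in all dimensions from $388$ on.

The theorem is deduced from Theorem \ref{thmblock}, which states that every action satisfying the hypothesis of the chain theorem is linear. There the dimension is arbitrary. The proof uses neither the chain theorem nor the connectedness lemma behind it.

Our method comes from the obstructions to non-negative curvature in cohomogeneity one found by Grove, Verdiani, Wilking and Ziller \cite{GVWZ} and extended by C. He \cite{He}. The idea there is that a block in the principal isotropy group singles out a family of Killing fields. This family is controlled along normal geodesics by Jacobi field comparison, and it contains commuting pairs whose curvature is easy to compute. We use the same fields and the same $2$-planes in arbitrary cohomogeneity. Our new observation is that positive curvature on these planes makes the gradients of certain length functions pairwise obtuse. As a consequence the Killing fields themselves define a submersion onto a sphere in a space of matrices. A concavity theorem of L. Verdiani and W. Ziller \cite{VZ} then identifies the fibre.

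Comparing an action with a linear model through a transverse equivariant map is a classical device for multiaxial actions, see \cite{Da} and \cite{DHM}. Here the curvature forces such a map to be a fibre bundle. In cohomogeneity one, a version of the chain theorem for quasipositive curvature was proved by D. Wulle \cite{Wu}.

\smallskip

Section \ref{secprelim} fixes notation and collects the tools we quote. In Section \ref{secblocks} we state Theorem \ref{thmblock}, determine the slice representations, and reduce the problem to a totally geodesic submanifold, the core. Section \ref{secmetric} contains the consequences of positive curvature along the core, and Section \ref{secproof} the construction of the diffeomorphism. The theorem above is derived in Section \ref{seccohom}. A lemma on representations is proved in Appendix \ref{apprep}.

\section{Preliminaries}\label{secprelim}

We refer to \cite{Br} for the slice theorem, the principal orbit theorem and the equivariant embedding theorem of Mostow and Palais. The isotropy group at $p$ is $G_p$, its Lie algebra is $\fg_p$, and the \emph{slice} $S_p$ is the normal space of the orbit. Points on principal orbits are called \emph{regular}. All real inner products are written $\ip{\,,}$.

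Let $\F$ be $\R$, $\C$ or $\Qua$, and accordingly let
\[
(G,d)=(SO(n),3),\quad (SU(n),3)\quad\text{or}\quad(Sp(n),2).
\]
We regard $\F^n$ as a right vector space with Hermitian product $u^*v$. Subspaces of $\F^n$, their dimensions and orthogonality are understood over $\F$. For a subspace $U$, let $\I(U)$ be the group of all $\F$-linear isometries of $U$, extended by the identity on $U^\perp$. Put $G(U)=G\cap\I(U)$, with Lie algebra $\fg(U)$.

Suppose $\dim U\geq d$. Then $G(U)$ is transitive on the unit sphere of $U$, and the real endomorphisms of $U$ commuting with it are the scalars in $\F$. Hence
\begin{equation}\label{eqnschur}
\text{invariant real bilinear forms on $U$ vanish on orthogonal pairs.}
\end{equation}
For $v\in U^\perp$ and $\xi\in U$ put $E_{v,\xi}=\xi v^*-v\xi^*$, and let $\fq$ be the span of these matrices. If $\fz$ is the centralizer of $\fg(U)$, then
\begin{equation}\label{eqndecomp}
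\fg=\fg(U)\oplus\fz\oplus\fq,\qquad [\fq,\fq]\subset\fg(U)\oplus\fz .
\end{equation}
The $G(U)$-module $\fq$ is a sum of $n-\dim U$ copies of $U$. Its irreducible submodules are the spaces $\fq_v=\{E_{v,\xi}\mid\xi\in U\}$ with $v\ne0$, and $\fg(U)+\fq_v$ generates $\fg(U+v\F)$. On a Riemannian $G$-manifold, $X_{v,\xi}$ denotes the Killing field generated by $E_{v,\xi}$.

\smallskip

Killing fields $X,Y,Z$ satisfy $2\nabla_XX=-\nabla|X|^2$ and
\begin{equation}\label{eqnkoszul}
2\ip{\nabla_XY,Z}=\ip{[X,Y],Z}+\ip{[X,Z],Y}+\ip{X,[Y,Z]}.
\end{equation}
If $[X,Y]=0$, then the functions $\ip{\nabla_YY,X}$ and $\ip{\nabla_XY,X}$ are invariant under both flows. Differentiating them gives
\begin{equation}\label{eqncurv}
\ip{R(X,Y)Y,X}=|\nabla_XY|^2-\ip{\nabla_XX,\nabla_YY}.
\end{equation}

Along a geodesic perpendicular to the orbits, the Killing fields of an action are Jacobi fields with $\ip{X',Y}=\ip{X,Y'}$. We apply to them \cite[Theorem A]{VZ}, in its form for parallel subbundles.

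\begin{thm}[Verdiani--Ziller]\label{thmVZ}
Let $c$ be a geodesic in a positively curved manifold, $E\subset\dot c^\perp$ a parallel subbundle and $V$ a Euclidean space. Let $J_t:V\to E_t$ be isomorphisms such that each $J_tv$ is a Jacobi field and $J_t'J_t^{-1}$ is symmetric. Then for $v\neq0$ the function $\ip{(J_t^*J_t)^{-1}v,v}^{-1/2}$ has negative second derivative.
\end{thm}

Finally we need the following consequence of G. Schwarz's theorem \cite{Sc} that the smooth invariants of a representation of a compact Lie group are smooth functions of the polynomial invariants.

\begin{lem}\label{lemschwarz}
Let $\I(\F^j)$ act on the pairs $(y,x)\in\R^b\times\F^{j\times j}$ by left multiplication on $x$. Every smooth invariant function has the form $\Phi(y,x^*x)$, and every smooth equivariant map to $\F^j$ has the form $x\,\Phi(y,x^*x)$, with $\Phi$ smooth.
\end{lem}

\begin{proof}
The polynomial invariants of a system of vectors in $\F^j$ are generated by the real components of their Hermitian products. This gives the first claim. For an equivariant map $\beta$ and $z\in\F^j$, it also shows that $\ip{\beta(y,x),z}$ is a smooth function of $(y,x^*x,x^*z,z^*z)$. Now differentiate at $z=0$.
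\end{proof}

\section{Blocks and slice representations}\label{secblocks}

We begin with the general statement from which the theorem in the introduction will follow.

\begin{thm}\label{thmblock}
Let $G=SO(n)$, $SU(n)$ or $Sp(n)$ act isometrically and non-trivially on a closed connected positively curved manifold $M$. Suppose that a principal isotropy group contains $G(U_0)$, where $m=\dim U_0\geq d$. Choose $m$ maximal and put $r=n-m$. Let $C$ be a compact Lie group which acts isometrically on $M$ and commutes with $G$.

Then there are a closed subgroup $\hat C\subset\I(\F^r)\times C$, which projects onto $C$ with kernel $L$, and an orthogonal representation of $\hat C$ on some $\R^a$, $a\geq0$, such that
\begin{enumerate}
\item $L$ acts freely on the unit sphere $\sph$ of $\R^a\oplus\Hom_\F(\F^n,\F^r)$;
\item $M$ is $G\times C$-equivariantly diffeomorphic to $\sph/L$.
\end{enumerate}
Here $G$ acts on $\sph$ through $\F^n$, and $\hat C$ through $\R^a$ and $\F^r$.
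\end{thm}

\begin{rem}\label{remcross}
If $M$ is simply connected, then $L$ is connected. A connected group acting freely and linearly on a sphere is trivial, or is $S^1$ or $S^3$ with the Hopf action. So $M$ is then a sphere or a complex or quaternionic projective space.
\end{rem}

\begin{rem}
The exotic Kervaire spheres of dimension $2n-1\geq9$ carry cohomogeneity one actions of $SO(2)\times SO(n)$. These admit no invariant metric of positive curvature \cite{BH}, or even of non-negative curvature \cite{GVWZ}. The factor $SO(n)$ has principal isotropy group $SO(n-2)$. By Theorem \ref{thmblock}, invariance under this factor alone already excludes positive curvature.
\end{rem}

We keep the hypotheses of Theorem \ref{thmblock} until the end of Section \ref{secproof}. The local structure of such actions also underlies Wilking's construction of chains \cite{Wi}. We prove it in the form we need.

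\begin{defn}
A \emph{block at} $p\in M$ is a subspace $U\subset\F^n$ of dimension at least $d$ which is maximal under inclusion among the subspaces with $G(U)\subset G_p$.
\end{defn}

\begin{lem}\label{lemblock}
The algebra $\fg_p$ preserves every block at $p$, and distinct blocks at $p$ are orthogonal.
\end{lem}

\begin{proof}
For a block $U$, we have $\fg_p=\fg(U)\oplus(\fg_p\cap\fz)\oplus(\fg_p\cap\fq)$ by (\ref{eqndecomp}). By maximality the last summand contains no $\fq_v$, so it vanishes. Thus $\fg_p$ preserves $U$. If $U'$ is another block, then $U\cap U'$ is a proper $\fg(U)$-submodule of $U$, hence zero. Therefore $\fg(U)U'\subset U\cap U'=0$, that is, $U'\perp U$.
\end{proof}

The next lemma concerns the planes used in \cite{He}. Up to a factor, our $X$ and $Y$ correspond to the sum and the difference of the two vectors chosen there.

\begin{lem}\label{lemregular}
Let $U$ be a block at a regular point $p$.
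\begin{enumerate}
\item Let $u,v\in U^\perp$ and $\xi,\eta\in U$ be orthonormal pairs, and put $X=X_{u,\xi}$, $Y=X_{v,\eta}$. At $p$, the vectors $\nabla_XX$ and $\nabla_YY$ are fixed by $G(U)$, and
\[
\ip{R(X,Y)Y,X}=-\ip{\nabla_XX,\nabla_YY}.
\]
\item $U$ is the only block at $p$. In particular $\dim U=m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The slice representation is trivial, so $T_pM$ is the orthogonal sum of $\fq\cdot p$ and the fixed space $T^0$ of $G(U)$. By (\ref{eqndecomp}), the fields generated by $[\fq,\fq]$ have values in $T^0$ at $p$. So (\ref{eqnkoszul}) shows that $\nabla_ZZ'\in T^0$ for all fields $Z,Z'$ generated by $\fq$. For fixed $u,v$ and $t\in T^0$, the number $\ip{\nabla_{X_{u,\xi}}X_{v,\eta},t}$ is an invariant bilinear form in $(\xi,\eta)$. Hence $\nabla_XY=0$ at $p$ by (\ref{eqnschur}). Since $X$ and $Y$ commute, the formula follows from (\ref{eqncurv}).

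(2) Suppose that $U'\perp U$ is a second block, and take $u,v\in U'$ in (1). The matrices $E_{v',\xi'}$ with $v'\in U'$ and $\xi'\in U$ span an irreducible $G(U)\times G(U')$-module which occurs only once in $\fg$. Consequently the linear form $Z\mapsto\ip{Z\cdot p,X(p)}$ on $\fg$ is a multiple of $Q(Z,E_{u,\xi})$, where $Q$ is a bi-invariant inner product. By (\ref{eqnkoszul}), $\nabla_XX$ is then normal to the orbit, and so it is fixed by $G_p$. An element of $G(U)\times G(U')$ carries $X$ to $Y$. Therefore $\nabla_XX=\nabla_YY$, and $\ip{R(X,Y)Y,X}\leq0$. This is a contradiction, as $X(p)$ and $Y(p)$ are linearly independent.
\end{proof}

\begin{prop}\label{propslice}
At each $p\in M$ there is a unique block $U_p$ which contains all limits of blocks at regular points tending to $p$. Write $U=U_p$ and $\dim U=m+j$. As $G(U)$-modules,
\[
S_p=S^0\oplus U^j,\qquad T_pM=T^0\oplus U^r,
\]
with $S^0$ and $T^0$ trivial. For small $(y,x)\in S^0\oplus U^j$ we have
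\begin{equation}\label{eqnUq}
U_{\exp_p(y,x)}=U\cap x^\perp,
\end{equation}
where $x^\perp$ is the orthogonal complement of the $j$ components of $x$.
\end{prop}

\begin{proof}
The isotropy algebras at the regular points of a small slice are conjugate under the identity component of $G_p$, which preserves each block at $p$. So the blocks at these points all lie in one block $U$ at $p$. Every point near $p$ is moved into the slice by a group element near the identity, and the first claim follows.

By continuity, every vector of $S_p$ is fixed by $G(U')$ for some $m$-dimensional $U'\subset U$. Lemma \ref{lemrep} gives $S_p=S^0\oplus U^i$ for some $i$. Let $q=\exp_p(y,x)$. Then $G_q\cap G(U)=G(U\cap x^\perp)$, so $U\cap x^\perp$ has dimension at least $m$. A block at $q$ containing it lies in a block at $p$, which must be $U$. Hence $U\cap x^\perp$ is a block at $q$. Its dimension is $m$ for generic $(y,x)$, so $i=j$. It contains the limits of the corresponding spaces at regular points of the slice tending to $q$, which proves (\ref{eqnUq}). Finally, $\fg/\fg_p$ is the sum of a trivial module and $\fq\cong U^{r-j}$.
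\end{proof}

Clearly $U_{gp}=gU_p$ for $g\in G$, and $U_{cp}=U_p$ for $c\in C$. We put
\[
V=U_0^\perp,\qquad A=\I(V),\qquad N=\{p\in M\mid U_0\subset U_p\},
\]
and call $N$ the \emph{core}. Every $a\in A$ is the restriction to $V$ of some $\hat a\in G$ preserving $U_0$, which is unique modulo $G(U_0)$. In this way $A\times C$ acts on $N$.

\begin{lem}\label{lemcore}
The core is a union of components of the fixed point set of $G(U_0)$, and hence compact and totally geodesic. It meets every orbit, and its regular points are dense in it. If $p$ and $gp$ lie in $N$, then $g\in\hat a\,G(U_p)$ for some $a\in A$.
\end{lem}

\begin{proof}
Let $p$ and $q=g\exp_p(y,x)$ be fixed by $G(U_0)$, with $g$ near the identity and $(y,x)$ small. Then $G(g^{-1}U_0)$ fixes $p$ and $(y,x)$. As $g^{-1}U_0$ is close to $U_0$, both spaces lie in the same block at $p$. By (\ref{eqnUq}), $q\in N$ if and only if this block is $U_p$, that is, if and only if $p\in N$. This proves the first claim.

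The others hold because $G(U_p)$ is transitive on the $m$-dimensional subspaces of $U_p$, and $G$ on those of $\F^n$. For density, note that $G(U_p)$ moves every regular point of the slice at $p\in N$ into $N$.
\end{proof}

\begin{prop}\label{propextend}
Let $M$ and $M'$ satisfy the hypotheses of Theorem \ref{thmblock} with the same $G$, $C$ and $m$. Let $\psi:N\to N'$ be an $A\times C$-equivariant diffeomorphism of their cores with $U_{\psi(p)}=U_p$ for all $p$. Then $\psi$ extends to a $G\times C$-equivariant diffeomorphism $M\to M'$.
\end{prop}

\begin{proof}
By Lemma \ref{lemcore}, $\Psi(gp)=g\psi(p)$ is a well defined equivariant bijection. By symmetry it suffices to show that $\Psi$ is smooth on a slice at each $p\in N$. Put $U=U_p$ and $U_1=U\cap V$, so that $\dim U_1=j$. In exponential coordinates at $p$ and $\psi(p)$, the map $\psi$ restricts to a smooth $\I(U_1)$-equivariant map from a neighborhood of $0$ in $S^0\oplus U_1^j$ to $T^0\oplus U_1^r=T_{\psi(p)}N'$. By Lemma \ref{lemschwarz}, near $0$ it has the form
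\[
(y,x)\longmapsto\big(\Phi_0(y,x^*x),\ x\,\Phi_1(y,x^*x)\big),
\]
where $\Phi_0$ and $\Phi_1$ are smooth with values in $T^0$ and $\F^{j\times r}$. The same formula defines a smooth $G(U)$-equivariant map from $S^0\oplus U^j$ to $T^0\oplus U^r$. It agrees with $\Psi$ near $0$, since every $G(U)$-orbit in the slice meets $S^0\oplus U_1^j$.
\end{proof}

\section{Restrictions on the Metric Along the Core}\label{secmetric}

For $p\in N$, let $\nu_p$ be the space of $G(U_0)$-equivariant real linear maps $\alpha:U_0\to T_pM$. We define $(\alpha\lambda)(\xi)=\alpha(\xi\bar\lambda)$ for $\lambda\in\F$, and $|\alpha|=|\alpha(\xi)|$ for any unit vector $\xi$. Then $\nu$ is a smooth Hermitian $\F$-vector bundle of rank $r$ over $N$. The group $C$ acts on it by differentials, and $A$ acts by $\alpha\mapsto\hat a_*\circ\alpha\circ\hat a^{-1}$.

The Killing fields define $\F$-linear maps
\[
s_p:V\to\nu_p,\qquad (s_pv)(\xi)=X_{v,\xi}(p).
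\]
They depend smoothly on $p$ and satisfy $a\cdot s_pv=s_{ap}(av)$ and $c\cdot s_pv=s_{cp}v$. We put
\[
P=s^*s,\qquad f_v=|sv|^2=\ip{Pv,v}.
\]
Thus $P$ is the endomorphism which describes the metric on the Killing fields generated by $\fq$.

\begin{lem}\label{lems}
Let $p\in N$, $U_1=U_p\cap V$ and $j=\dim U_1$.
\begin{enumerate}
\item $\ker s_p=U_1$.
\item $\I(U_1)$ fixes $p$ and acts trivially on $\nu_p$.
\item Every $\F$-linear map $U_1\to(\im s_p)^\perp$ has the form $v\mapsto\nabla_x(sv)$ for some $x\in U_1^j\subset S_p\cap T_pN$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v\in U_1$, then $E_{v,\xi}\in\fg(U_p)$. Conversely, if $E_{v,\xi}\in\fg_p$ with $\xi\neq0$, then it preserves $U_p$, so $v\in U_p$. This proves (1).

For $a\in\I(U_1)$ we have $\hat a\in G(U_p)$. By Proposition \ref{propslice}, each $\alpha\in\nu_p$ has the form $\xi\mapsto(\xi\lambda_1,\dots,\xi\lambda_r)\in U_p^r$, and so commutes with $\hat a$. This proves (2).

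The space $(\im s_p)^\perp$ has dimension $j$ and consists of the maps with values in $S_p$. For $v\in U_1$ the field $X_{v,\xi}$ vanishes at $p$, so its derivative is given by the isotropy representation:
\[
\nabla_xX_{v,\xi}=(\xi\,v^*x_1,\dots,\xi\,v^*x_j)\in U_0^j\subset S_p .
\]
Hence $x\mapsto\nabla_xs|_{U_1}$ is an injective real linear map from $U_1^j$ to $\Hom_\F(U_1,(\im s_p)^\perp)$. Both spaces have the same dimension, and (3) follows.
\end{proof}

\begin{prop}\label{propobtuse}
Let $u,v\in V$ be orthonormal, with $s_pu\neq0$ and $s_pv\neq0$. Then $\ip{\nabla f_u,\nabla f_v}<0$ at $p$.
\end{prop}

\begin{proof}
Choose orthonormal $\xi,\eta\in U_0$, and put $X=X_{u,\xi}$ and $Y=X_{v,\eta}$. At a regular point of $N$, Lemma \ref{lemregular} shows that $\nabla_XX$ is tangent to $N$, so it equals $-\frac12\nabla f_u$. The same holds for $Y$, and we obtain
\[
4\ip{R(X,Y)Y,X}=-\ip{\nabla f_u,\nabla f_v}.
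\]
By density this holds on all of $N$. At $p$ the vectors $X$ and $Y$ are non-zero, and orthogonal by (\ref{eqnschur}). So the left hand side is positive.
\end{proof}

Let $\Fr\to N$ be the bundle of $\F$-linear isometries $e:\nu_p\to\F^r$. It is a compact manifold on which $B=\I(\F^r)$ acts freely with quotient $N$. Let $W=\Hom_\F(V,\F^r)$, with the inner product $\mathrm{Re}\tr(w^*w')$, and define
\[
\sigma:\Fr\to W,\qquad \sigma(e)=e\circ s_p .
\]
This map is equivariant under $A\times B\times C$, which acts on $W$ by $w\mapsto bwa^{-1}$. We write $\Fr_0=\sigma^{-1}(0)$, $\rho=|\sigma|$ and $\hat\sigma=\sigma/\rho$.

\begin{thm}\label{thmsubmersion}
Let $e\in\Fr$ lie over $p$, and put $w=\sigma(e)$. If $d\sigma_e$ is not surjective, then $w\neq0$, and there are an orthonormal basis $\{v_i\}$ of $(\ker w)^\perp$ and numbers $t_i>0$ with
\begin{equation}\label{eqnrelation}
\sum_it_i\nabla f_{v_i}(p)=0 .
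\end{equation}
Moreover $\hat\sigma:\Fr\setminus\Fr_0\to\sph(W)$ is a submersion onto an open subset of the unit sphere of $W$.
\end{thm}

\begin{proof}
Let $\zeta\neq0$ be orthogonal to the image of $d\sigma_e$. This image contains the tangent spaces of the orbits $Bw$ and $Aw$. Hence $\zeta w^*$ and $w^*\zeta$ are Hermitian. Put $U_1=\ker w$, and write $w$ and $\zeta$ in block form for $V=U_1^\perp\oplus U_1$ and $\F^r=\im w\oplus(\im w)^\perp$. The two conditions give
\[
w=\begin{pmatrix}w_1&0\\0&0\end{pmatrix},\qquad
\zeta=\begin{pmatrix}w_1T&0\\0&\zeta_2\end{pmatrix},
\]
where $w_1$ is invertible and $T$ is Hermitian. Let $\{v_i\}$ be an orthonormal eigenbasis of $T$, with eigenvalues $t_i\in\R$. For $\tilde x\in T_e\Fr$ lying over $x\in T_pN$ we get
\begin{equation}\label{eqnpair}
0=\ip{d\sigma(\tilde x),\zeta}=\frac12\sum_it_i\,df_{v_i}(x)+\ip{e\circ\nabla_xs|_{U_1},\zeta_2}.
\end{equation}
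The element $-1\in\I(U_1)$ fixes $p$, preserves each $f_{v_i}$, and acts as $-1$ on $U_1^j$. So the sum in (\ref{eqnpair}) vanishes for $x\in U_1^j$, and Lemma \ref{lems}(3) gives $\zeta_2=0$. It follows that $T\neq0$, that $w\neq0$, and that (\ref{eqnrelation}) holds.

Replacing $\zeta$ by $-\zeta$ if necessary, we may assume that some $t_i$ is positive. Put
\[
z=\sum_{t_i>0}t_i\nabla f_{v_i}=\sum_{t_l\leq0}|t_l|\,\nabla f_{v_l}.
\]
By Proposition \ref{propobtuse}, $\ip{z,\nabla f_{v_l}}<0$ whenever $t_l\leq0$. The second expression for $z$ then gives $|z|^2\leq0$. So $z=0$, and there is no index with $t_l\leq0$.

Finally $\ip{\zeta,w}=\sum t_if_{v_i}(p)>0$. Thus no non-zero vector is orthogonal to both $w$ and the image of $d\sigma_e$, which means that $\hat\sigma$ is a submersion.
\end{proof}

From now on we identify $V$ with $\F^r$, so that $A$ and $B$ are two copies of the same group. Let
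\[
w_0=\Id/\sqrt r,\qquad Y=\hat\sigma^{-1}(w_0),\qquad K=B\times C .
\]
The isotropy group of $w_0$ consists of the triples $(b,b,c)$, and through these $K$ acts on the manifold $Y$. As $B$ acts freely at $w_0$, the projection $Y\to N$ is an injective immersion. It identifies $Y$ with the set of points where $P$ is a positive multiple of $\Id$, and the action of $K$ with that of $A\times C$.

\begin{thm}\label{thmmorse}
If $p\in Y$ is a critical point of $\rho|_Y$, then $\rho(q)<\rho(p)$ for all $q\in Y\setminus Ap$, and the Hessian of $\rho|_Y$ is negative definite on the normal space of $Ap$ in $Y$.
\end{thm}

\begin{proof}
At a critical point the radial direction is not in the image of $d\sigma$. So (\ref{eqnrelation}) holds for an orthonormal basis $\{v_i\}$ of $V$ and numbers $t_i>0$. On the open set $N^\circ\subset N$ where $P$ is invertible, that is, where $U_q=U_0$, define
\[
h=\sum_it_i\,\ip{P^{-1}v_i,v_i}^{-1/2}.
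\]
On $Y$ this is a positive constant multiple of $\rho$. If $P(p)=\lambda\,\Id$, then
\[
dh_p=\frac1{2\sqrt\lambda}\sum_it_i\,df_{v_i}=0.
\]

Let $c$ be a geodesic in $N^\circ$ which is perpendicular to the $G$-orbits, and fix a unit vector $\xi\in U_0$. Parallel translation commutes with $G(U_0)$, so the spaces $E_t=\{\alpha(\xi)\mid\alpha\in\nu_{c(t)}\}$ are parallel. Theorem \ref{thmVZ} applies to $J_tv=X_{v,\xi}(c(t))$, for which $J_t^*J_t=P$. Therefore
\begin{equation}\label{eqnconcave}
(h\circ c)''<0 .
\end{equation}

Let $q\in Y\setminus Ap$. Then $q\notin Gp$ by Lemma \ref{lemcore}. Let $c:[0,1]\to M$ be a shortest geodesic from $p$ to $Gq$. Since $U_p=U_0$, the group $G(U_0)$ fixes $S_p$, and so $c$ lies in $N$. In particular $c(1)\in Gq\cap N=Aq\subset Y$. The isotropy groups at interior points of a shortest geodesic between two orbits fix the whole geodesic, so they lie in $G_p$. Hence $c$ lies in $N^\circ$. Now (\ref{eqnconcave}) and $dh_p=0$ give $h(c(1))<h(p)$, that is, $\rho(q)<\rho(p)$.

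Since $dh_p=0$ on all of $T_pN=T_p(Ap)\oplus S_p$, the Hessian of $h|_Y$ at $p$ is the restriction of the Hessian of $h$. The latter is negative definite on $S_p$ by (\ref{eqnconcave}).
\end{proof}

\section{Proof Of Theorem \ref{thmblock}}\label{secproof}

By Theorem \ref{thmsubmersion}, $0$ is a regular value of $\sigma$. We lift the radial lines of $W$ by an invariant connection. For some $\eps\in(0,1/4)$ this gives an $A\times K$-equivariant identification
\begin{equation}\label{eqntube}
\{\rho\leq4\eps\}=\{w\in W\mid|w|\leq4\eps\}\times\Fr_0,\qquad\sigma(w,f)=w .
\end{equation}
If $\Fr_0$ is empty, we choose $\eps$ so that both sides are empty. By Lemma \ref{lems}(2), $A$ acts trivially on $\Fr_0$. We first trivialize $\hat\sigma$ in a way compatible with (\ref{eqntube}).

\begin{lem}\label{lemtrivial}
The map $\hat\sigma$ is onto, and there is a smooth, $A$-invariant, $K$-equivariant map $\phi:\Fr\setminus\Fr_0\to Y$ which is a diffeomorphism on each fibre of $\hat\sigma$ and satisfies $\phi(w,f)=(|w|w_0,f)$ for $0<|w|\leq2\eps$.
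\end{lem}

\begin{proof}
The manifold $\cE=\{\rho\geq\eps\}$ is compact and non-empty, and $\hat\sigma$ is a submersion on $\cE$ and on its boundary. As $\sph(W)/B$ is connected, $\hat\sigma:\cE\to\sph(W)$ is a surjective fibre bundle. Denote its fibres by $\cE_w$. The isotropy group $A_w=\I(\ker w)$ acts trivially on $\cE_w$ by Lemma \ref{lems}(2).

\textsc{Step 1:} There is a smooth, $A$-invariant, $K$-equivariant map $\iota_1$ from $\cE$ to an orthogonal $K$-module which embeds every fibre.

Let $\mathcal O\subset\sph(W)$ be an orbit of $A\times K$. The group $A$ has a single orbit type on $\cE|_{\mathcal O}$, so the quotient is a compact smooth $K$-manifold, possibly with boundary. Each $\cE_w$ with $w\in\mathcal O$ embeds in this quotient, since $A_w$ acts trivially on it. Embed the quotient equivariantly in an orthogonal $K$-module, extend the resulting map from $\cE|_{\mathcal O}$ to $\cE$, and average over $A\times K$. The map obtained embeds all fibres over a neighborhood of $\mathcal O$. A direct sum of finitely many such maps is the required $\iota_1$.

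\textsc{Step 2:} We make the images of the fibres agree near their boundaries.

Let $\iota_0$ be an equivariant embedding of $\Fr_0$ in an orthogonal $K$-module. Choose smooth functions $\chi_0,\chi_1$ such that $\chi_0(t)\neq0$ exactly for $t<3\eps$, and $\chi_1(t)\neq0$ exactly for $t>2\eps$. In terms of (\ref{eqntube}), put
\[
\iota=\big(\rho,\ \chi_0(\rho)\,\iota_0(f),\ \chi_1(\rho)\,\iota_1\big).
\]
This map has the properties listed in Step 1, and the part $\rho\leq2\eps$ of $\iota(\cE_w)$ is independent of $w$.

\textsc{Step 3:} We deform each fibre to $\cE_{w_0}$.

Let $\Delta$ be the convex set of positive semidefinite Hermitian $r\times r$ matrices of trace one. By polar decomposition, each $w\in\sph(W)$ lies in the $A$-orbit of $\sqrt\Theta$, where $\Theta=ww^*\in\Delta$. So $Y_\Theta=\iota(\cE_w)$ depends only on $\Theta$. These compact submanifolds vary continuously in the $C^\infty$ topology on $\Delta$, and smoothly where $\Theta$ is positive definite. By compactness there is $\delta>0$ such that, for $|\Theta-\Theta'|<\delta$, the nearest point projection $\pi_{\Theta'}$ onto $Y_{\Theta'}$ restricts to a diffeomorphism $Y_\Theta\to Y_{\Theta'}$. It is the identity on the common collar from Step 2.

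Fix an integer $l>\mathrm{diam}(\Delta)/\delta$. For $e\in\cE_w$ put
\[
\Theta_i=\Big(1-\frac il\Big)ww^*+\frac il\,w_0w_0^*,\qquad
\phi(e)=(\iota|_{\cE_{w_0}})^{-1}\circ\pi_{\Theta_l}\circ\dots\circ\pi_{\Theta_1}(\iota(e)).
\]
The matrices $\Theta_1,\dots,\Theta_l$ are positive definite and depend smoothly on $e$, so $\phi$ is smooth. It is $A$-invariant, and it maps each fibre diffeomorphically onto $\cE_{w_0}$. It is $K$-equivariant because $(b,c)$ maps $Y_\Theta$ to $Y_{b\Theta b^{-1}}$ by an isometry of the ambient module. For $\eps\leq|w|\leq2\eps$ it is given by $\phi(w,f)=(|w|w_0,f)$, and this formula extends it to $\Fr\setminus\Fr_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmblock}]
The set $\bar Y=Y\cup\Fr_0$ is a compact $K$-manifold with boundary $\Fr_0$ and collar $(t,f)\mapsto(tw_0,f)$, on which $\rho=t$. Let $p$ be a maximum of $\rho$ on $\bar Y$. By Theorem \ref{thmmorse}, the critical set of $\rho|_Y$ is non-degenerate and is the single orbit of $B\subset K$ through $p$. It is also $K$-invariant. So $\hat C=K_p$ projects onto $C$, with kernel $L=\hat C\cap B$.

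Let $\R^a$ be the normal space at $p$ of this orbit in $Y$, and let $Z=K\times_{\hat C}\R^a$ be its normal bundle. The equivariant Morse--Bott lemma, together with the flow of an invariant gradient-like vector field equal to $\partial/\partial t$ on the collar, identifies $\bar Y$ with the disk bundle of $Z$. If $\Fr_0$ is empty, then minima of $\rho$ are critical too, so $Y$ is a single orbit and $a=0$. Regarding the disks as hemispheres, we obtain a $K$-equivariant diffeomorphism
\[
\bar Y\cong\{(z,t)\in Z\times[0,1]\mid|z|^2+t^2=1\}.
\]
After reparametrizing the flow lines, it has the form
\[
(tw_0,f)\longmapsto\big(\sqrt{1-t^2}\,\theta(f),\,t\big)
\]
near the boundary, where $\theta$ is an equivariant diffeomorphism from $\Fr_0$ onto the unit sphere bundle of $Z$.

Write $\phi(e)=(z(e),t(e))$ and consider
\[
\Fr\setminus\Fr_0\longrightarrow\{(z,w)\in Z\times W\mid|z|^2+|w|^2=1\},\qquad
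e\longmapsto\big(z(e),\,t(e)\hat\sigma(e)\big).
\]
By Lemma \ref{lemtrivial} this is a diffeomorphism onto the part where $w\neq0$. It is $A\times K$-equivariant, where $K$ acts diagonally and $A$ acts on $W$ only. Near $\Fr_0$ it reads $(w,f)\mapsto(\sqrt{1-|w|^2}\,\theta(f),w)$. So it extends to an equivariant diffeomorphism
\[
\Fr\ \cong\ \{|z|^2+|w|^2=1\}\ \cong\ K\times_{\hat C}\sph(\R^a\oplus W).
\]
Since $B$ acts freely on $\Fr$, the group $L$ acts freely on $\sph(\R^a\oplus W)$. Dividing by $B$, we get an $A\times C$-equivariant diffeomorphism
\[
\psi:N\to\sph(\R^a\oplus W)/L .
\]
By construction, $\psi(p)=[y,w]$ implies $\ker w=\ker s_p=U_p\cap V$.

Regard $W$ as the space of maps in $\Hom_\F(\F^n,\F^r)$ which vanish on $U_0$. Every $G$-orbit in the sphere $\sph$ of the theorem meets $\sph(\R^a\oplus W)$, so $L$ acts freely on $\sph$. The quotient $M'=\sph/L$ is positively curved by O'Neill's formula. The isotropy group in $G$ of $[y,w]\in M'$ contains $G(\ker w)$ and preserves $\ker w$, where the kernel is now taken in $\F^n$. Hence $\ker w$ is a block at this point, of dimension $m$ for generic $w$. So $M'$ satisfies the hypotheses of the theorem with the same $m$, and passing to limits gives $U_{[y,w]}=\ker w$. Thus the target of $\psi$ is the core of $M'$, and $U_{\psi(p)}=U_p$. Proposition \ref{propextend} completes the proof.
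\end{proof}

\section{Actions of Small Cohomogeneity}\label{seccohom}

In this section $G$ is any compact connected Lie group acting isometrically and almost effectively, with cohomogeneity $k\geq1$, on a closed connected positively curved manifold $M$. Let $H$ be a principal isotropy group, with Lie algebra $\fh$, and put $\kappa=k+1$. We show that Theorem \ref{thmblock} applies to a normal subgroup of $G$ when $\dim M$ is large.

We use two results of Wilking \cite{Wi}. The first is the rank estimate
\begin{equation}\label{eqnrank}
\rk\fg-\rk\fh\leq\kappa .
\end{equation}
It follows by induction on $k$. By Berger's theorem on torus actions some isotropy group has corank at most one, and this group acts on the unit sphere of its slice with cohomogeneity $k-1$ and the same principal isotropy group. The second result is part of \cite[Theorem 7]{Wi}. A \emph{face} of $M/G$ is the closure of a component of an orbit type stratum of codimension one.

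\begin{thm}[Wilking]\label{thmfaces}
The orbit space $M/G$ has at most $k+1$ faces.
\end{thm}

The isotropy algebras of the effective transitive actions on spheres are
\begin{equation}\label{eqnlist}
\lieso(m),\ \ \liesu(m),\ \ \lieu(m),\ \ \liesp(m),\ \ \liesp(m)\oplus\lieu(1),\ \ \liesp(m)\oplus\liesp(1),\ \ \fg_2,
\end{equation}
see \cite[p.~179]{Be}. We call an irreducible representation of $\fh$ \emph{spherical} if it is obtained from a summand of the isotropy representation of such a sphere through a surjection of $\fh$ onto the isotropy algebra.

Part (2) of the next lemma is Wilking's isotropy lemma. The idea of controlling the factors of $\fh$ by the faces is also his, see \cite[Corollary 12.1]{Wi}. We give a proof since we need part (3) as well.

\begin{lem}\label{lemfaces}
There are ideals $\fn_1,\dots,\fn_f$ of $\fh$, with $f\leq\kappa$, such that
\begin{enumerate}
\item each $\fh/\fn_i$ occurs in (\ref{eqnlist}), and $\bigcap\fn_i=0$;
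\item every non-trivial irreducible summand of $\fg/\fh$ is spherical;
\item if $[\fh,\fh]=\fa\oplus\fb$ is a sum of ideals and each $\fn_i$ contains $\fa$ or $\fb$, then on each irreducible summand of $\fg/\fh$ one of $\fa$, $\fb$ acts trivially.
\end{enumerate}
\end{lem}

\begin{proof}
The statement concerns Lie algebras only. So we may pass to finite covers of $M$ and $G$ and assume that $M$ is simply connected. Let $M_0$ be the open set of points whose orbits have maximal dimension. We call $q\notin M_0$ a \emph{face point} if it lies over a stratum of codimension one. Then $S_q=\R^{k-1}\oplus\R^\ell$ with $\ell\geq2$, where $G_q$ acts trivially on the first summand and transitively on the unit sphere of the second. Let $\fn_q$ be the kernel of the slice representation of $\fg_q$.

Consider the unit vectors which are normal to the orbits, have principal isotropy group, and lie over a stratum of codimension $j$ in $M/G$. They form a manifold of dimension $\dim(G/H)+2k-1-j$. By Sard's theorem, applied to the geodesic flow, there is a geodesic $c:\R\to M$ perpendicular to the orbits which starts at a regular point and misses all strata with $j\geq2$. We take $H=G_{c(0)}$. Then $\fg_{c(t)}=\fh$ except at isolated times, at which $c(t)$ is a face point.

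Only finitely many ideals of $\fh$ are conjugate in $\fg$ to a given one, because conjugate subspaces of a Cartan subalgebra are conjugate under the Weyl group. So along any path in $M_0$ starting at $c(0)$, an ideal $\fa\subset\fh$ has a unique continuous extension by conjugate ideals of the isotropy algebras. The complement of $M_0$ is a finite union of submanifolds of codimension at least two. Hence $M_0$ is connected, and $\pi_1(M_0)$ is normally generated by small circles around those of codimension two. Such a circle can be taken in a slice, where it is an orbit of the identity component of the isotropy group. The isotropy algebra is constant along it, being the kernel of the slice representation. So the extension does not depend on the path, and we obtain ideals $\fa(p)\subset\fg_p$ for all $p\in M_0$.

The regular part of the slice at a face point $q$ is connected, and $\fn_q$ is an ideal in each of its isotropy algebras. So there is an ideal $\fn\subset\fh$ with $\fn(p)=\fn_q$ on this set, and $\fn$ is locally constant in $q$. By Theorem \ref{thmfaces}, at most $\kappa$ ideals $\fn_i$ arise in this way. Each $\fh/\fn_i$ occurs in (\ref{eqnlist}).

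Suppose that $q$ gives rise to $\fn_i$, and that $\fa\subset\fn_i$. For $p$ in the regular part of the slice, $\fa(p)$ is an ideal of $\fn_q$ and hence of the reductive algebra $\fg_q$. So $\fa(p)$ does not depend on $p$, and $\fa(c(t))$ does not change when $c$ crosses $q$. For $\fa=\bigcap\fn_i$ it follows that $\fa(c(t))=\fa$ wherever it is defined. In the situation of (3), one of $\fa(c(t))$ and $\fb(c(t))$ is unchanged at each crossing, and then so is the other, being its complement in $[\fh,\fh]$. Consequently, at every face point $q$ on $c$, the algebra $\fn_q$ contains $\bigcap\fn_i$, and in the situation of (3) it contains $\fa$ or $\fb$.

Now let $\tau$ be a non-trivial irreducible summand of $\fg/\fh$. The $\tau$-isotypic components $E_t\subset T_{c(t)}M$ are parallel. The Killing fields map the $\tau$-isotypic component of $\fg/\fh$ to $E_t$, isomorphically for $t=0$. If they did so for all $t$, Theorem \ref{thmVZ} would give a positive strictly concave function on $\R$, which is impossible. Hence $\tau$ occurs in $\fg_q/\fh$ for some face point $q$ on $c$. So $\tau$ is spherical and is annihilated by $\fn_q$. This proves (2) and (3). It also shows that $\bigcap\fn_i$ acts trivially on $T_{c(0)}M$, and therefore vanishes.
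\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
We may assume that the action is effective.

\textsc{Case 1:} $\fh$ has an ideal $\fs$ isomorphic to $\lieso(m)$ with $m\geq9$, to $\liesu(m)$ with $m\geq5$, or to $\liesp(m)$ with $m\geq3$.

In the isotropy representation of a sphere, such an ideal acts by trivial and standard representations only. By Lemma \ref{lemfaces}(2), $\fg=\fs\oplus\fz\oplus\fq$, where $\fz$ is the centralizer of $\fs$ and $\fq$ is a multiple of the standard representation $U$. Here $\fq\neq0$, since $\fh$ contains no non-zero ideal of $\fg$. The adjoint representation of $\fs$ occurs only once, so $\fs$ lies in a simple ideal $\fg'$ of $\fg$, which then contains $\fq$.

Since $U$ does not occur in $U\otimes_\R U$, we have $[\fq,\fq]\subset\fs\oplus\fz$. Thus $(\fg',\fs\oplus(\fz\cap\fg'))$ is an irreducible symmetric pair on whose isotropy representation $\fs$ acts by a multiple of $U$. In Cartan's list (see \cite[Chapter 7]{Be}) only the real, complex and quaternionic Grassmannians have this property. So $\fg'$ is $\lieso(n)$, $\liesu(n)$ or $\liesp(n)$, and $\fs$ is a standard block in it.

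In the orthogonal case, the kernel of $Spin(n)\to SO(n)$ is central and lies in $Spin(m)$, so it acts trivially on $M$. Hence in all cases Theorem \ref{thmblock} applies, with $C$ the connected subgroup of $G$ belonging to the ideal complementary to $\fg'$. The action of $G$ is therefore linear.

\smallskip

\textsc{Case 2:} $\fh$ has no such ideal. We show that $\dim M$ is below the bound in the theorem.

By Lemma \ref{lemfaces}(1), $\fh$ embeds in $\bigoplus\fh/\fn_i$. So it is a sum of at most $2\kappa$ factors from the list
\[
\lieu(1),\ \ \liesu(2),\ \ \liesu(3),\ \ \liesp(2),\ \ \fg_2,\ \ \liesu(4),\ \ \lieso(7),\ \ \lieso(8).
\]
For each of these, seven times the rank exceeds the dimension by at most $6$. Together with (\ref{eqnrank}) this gives
\begin{equation}\label{eqn19}
7\rk\fg-\dim\fh\leq7\kappa+12\kappa=19\kappa .
\end{equation}

Let $f_0$, $f_2$ and $f_8$ be the numbers of indices $i$ for which $\fh/\fn_i$ has a non-zero center, has two simple ideals, and is $\lieso(8)$, respectively. These three properties exclude one another, so $f_0+f_2+f_8\leq\kappa$. The center of $\fh$ has dimension at most $f_0$, and $\fh$ has at most $f_8$ ideals $\lieso(8)$. Form a graph whose vertices are the simple ideals of $\fh$, two of them being joined if they survive in the same $\fh/\fn_i$. It has at most $f_2$ edges.

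Suppose that two distinct simple ideals $\fs,\fs'$ of $\fh$ project non-trivially to the same simple ideal $\fg'$ of $\fg$. The subalgebra generated by $[\fs,\fg']$ is an ideal, hence equals $\fg'$, and so $\fs'$ does not centralize $[\fs,\fg']$. Thus $\fs$ and $\fs'$ both act non-trivially on some irreducible summand of $\fg$, which must occur in $\fg/\fh$. By Lemma \ref{lemfaces}(2), one of them has rank one. By Lemma \ref{lemfaces}(3), they lie in the same component of the graph.

Let $\fg^1,\dots,\fg^j$ be the simple ideals of $\fg$ of rank $r_i\geq4$. Let $\tilde\fg$ be their sum, and let $\tilde\fh=\fh\cap\tilde\fg$, an ideal of $\fh$. By the last paragraph, the simple ideals of $\tilde\fh$ lie in at most $j$ components of the graph. So there are at most $j+f_2$ of them, and at most $j$ of them have rank above one. Apart from $\lieso(8)$ they have rank at most three. Therefore
\[
\rk\tilde\fh\leq f_0+(j+f_2)+2j+f_8\leq\kappa+3j .
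\]
As $\fh/\tilde\fh$ embeds in $\fg/\tilde\fg$, we also have $\rk\tilde\fg-\rk\tilde\fh\leq\kappa$ by (\ref{eqnrank}). Hence
\begin{equation}\label{eqnbudget}
\sum_{i=1}^j(r_i-3)\leq2\kappa .
\end{equation}

If $\fg^i$ is classical, then $\dim\fg^i-7r_i\leq2r_i(r_i-3)\leq(4\kappa+6)(r_i-3)$. For $F_4$, $E_6$, $E_7$ and $E_8$, the quotient $(\dim\fg^i-7r_i)/(r_i-3)$ equals $24$, $12$, $21$ and $192/5$. For the center of $\fg$ and for simple ideals of rank at most three, the dimension is at most seven times the rank. Now (\ref{eqn19}) and (\ref{eqnbudget}) give
\begin{align*}
\dim M&=k+\dim\fg-\dim\fh\leq k+19\kappa+2\kappa\max\{4\kappa+6,\,192/5\}\\
&<(k+1)\max\{8k+40,\,97\}.
\end{align*}
So Case 2 does not occur under the hypothesis of the theorem. The last statement of the theorem follows from Remark \ref{remcross}.
\end{proof}

\begin{rem}
The bound on the dimension was used only to exclude Case 2. In that case $\rk\fh\leq4\kappa$, and every simple ideal of $\fh$ has rank at most four. So in any dimension, an effective action of cohomogeneity $k\geq1$ is linear if $\rk G>5(k+1)$, or if $H$ contains a simple subgroup of rank at least five.
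\end{rem}

\appendix

\section{Representations with a Block in the Principal Isotropy Group}\label{apprep}

The following fact was used in Proposition \ref{propslice}. It belongs to the known classification of representations with non-trivial principal isotropy group, and we include a direct proof. The notation is that of Section \ref{secprelim}.

\begin{lem}\label{lemrep}
Let $G=SO(n)$, $SU(n)$ or $Sp(n)$ with $n\geq d$. Let $E$ be an orthogonal $G$-module in which every vector is fixed by $G(U)$ for some $d$-dimensional subspace $U\subset\F^n$. Then $E$ is the sum of a trivial module and copies of $\F^n$.
\end{lem}

\begin{proof}
We may assume that $E$ is irreducible and non-trivial. Let $z$ be a regular vector, fixed by $G(U)$. The slice at $z$ is a trivial $G(U)$-module containing $z$, and the tangent space of the orbit is a quotient of $\fg/\fg(U)$. So as a $G(U)$-module, $E$ is the sum of a non-zero trivial module and at most $n-d$ copies of $U$. This holds for all $d$-dimensional $U$, since the groups $G(U)$ are conjugate.

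If $G=Sp(n)$, it follows that each weight has at most one non-zero coordinate, which is then $\pm1$. So $E=\Qua^n$.

If $G=SO(n)$, the coordinates of each weight lie in $\{0,\pm1\}$. If $G=SU(n)$, their differences do. In both cases the highest weight shows that one of the following holds:
\begin{enumerate}
\item $E$ is the real module underlying $\Lambda^j\F^n$, with $1\leq j\leq n/2$;
\item $n=2j$ with $j$ even, and $E$ is one half of $\Lambda^j\F^n$, namely an eigenspace of the Hodge star operator.
\end{enumerate}
Under $G(U)$, the module $\Lambda^j\F^n$ contains
\[
\binom{n-3}{j-1}+\binom{n-3}{j-2}=\binom{n-2}{j-1}
\]
copies of $U$, and each half contains half as many. In case (1) with $j\geq2$, this number is at least $n-2$, which is too large. In case (2) with $j\geq4$ we have $\frac12\binom{2j-2}{j-1}>2j-3$, which is again too large. In case (2) with $j=2$, the module $E$ is a single copy of $U$ and has no non-zero fixed vector. Hence $E=\F^n$.
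\end{proof}

\end{document}
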